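\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hO}{\widehat O}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\tOut}{\widetilde{\Out}}

\title{Approximating the RNA Partition Function\\ in Subcubic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
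The partition function of an RNA sequence of length $n$ is the total Boltzmann weight of its secondary structures. The dynamic program of [McCaskill, 1990] evaluates it, together with all base-pair probabilities, using $O(n^3)$ floating-point operations. Fast matrix multiplication reduces the number of arithmetic operations, but it calls for $\Theta(n)$-bit numbers and so does not reduce the running time.

We give a deterministic word-RAM algorithm that approximates the partition function and every base-pair probability within a factor $1\pm\eps$ in time
$n^{(3+\omega)/2+o(1)}\polylog(1/\eps)\le O(n^{2.626})\cdot\polylog(1/\eps)$.
This matches the best known bound for finding one structure with the most base pairs. The algorithm supports nearest-neighbor energies with dangling ends, coaxial stacking, interior loops of unbounded size and logarithmic multiloop penalties. It has two main ingredients:
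\begin{itemize}
\item We multiply nonnegative matrices with exponentially large entries, to small relative error in every entry, whenever one factor has monotone rows. This extends the monotone $(\min,+)$-product of [Chi, Duan, Xie, and Zhang, 2022] and [Jin, Park, Saha, and Xu, 2026] from optimization to summation.
\item We show that a negligible perturbation of the energies gives this form to every product in the inside and outside recursions.
\end{itemize}
The same bound holds for inside--outside computations in dense probabilistic context-free grammars. Conversely, a smaller exponent for base-pair probabilities with position-specific energies would give a smaller exponent for bounded-difference $(\min,+)$-product.
\end{abstract}

\section{Introduction}

Predicting RNA secondary structure is one of the classical applications of dynamic programming \cite{NJ80,ZS81}. A \emph{secondary structure} on the bases $1,\dots,n$ is a set of pairs $(i,j)$, $i<j$, such that no base lies in two pairs and no two pairs $(i,j),(k,l)$ satisfy $i<k<j<l$. An energy model assigns a free energy $E(\Sigma)$ to each structure $\Sigma$. At equilibrium the molecule adopts $\Sigma$ with probability proportional to the weight $e^{-E(\Sigma)/RT}$.

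In this paper we study the computation of the \emph{partition function} and the \emph{base-pair probabilities},
\[
Z=\sum_\Sigma e^{-E(\Sigma)/RT},\qquad
p_{ij}=\frac1Z\sum_{\Sigma\ni(i,j)}e^{-E(\Sigma)/RT}.
\]
McCaskill \cite{McC90} computed them with $O(n^3)$ additions and multiplications of nonnegative numbers. Since nothing cancels, $O(\log(n/\eps))$ bits of precision suffice for relative error $\eps$. His tables also allow structures to be sampled \cite{DL03,Pon08}. For long sequences the cubic time is an obstacle, which has led to beam-search heuristics without accuracy guarantees \cite{ZZMH20}.

The corresponding optimization problem, \emph{RNA folding}, asks for a structure with the most complementary pairs. Bringmann, Grandoni, Saha and Vassilevska Williams \cite{BGSV19} solved it in $O(n^{2.825})$ time by a reduction to the $(\min,+)$-product of bounded-difference matrices. Chi, Duan, Xie and Zhang \cite{CDXZ22} improved this to $n^{(3+\omega)/2+o(1)}$, where $\omega$ is the matrix multiplication exponent. Jin, Park, Saha and Xu \cite{JPSX26} made that bound deterministic.

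At first sight summation looks easier than optimization. Zakov, Tsur and Ziv-Ukelson \cite{ZTZ11} used Valiant's parser \cite{Val75} to compute $Z$ and all $p_{ij}$ with $n^{\omega+o(1)}$ arithmetic operations. However, the entries of the matrices range over a factor of $2^{\Theta(n)}$, and fast matrix multiplication is accurate only relative to the largest entries \cite{DDHK07}. With enough precision to protect the small entries, that algorithm takes $n^{\omega+1+o(1)}$ time, which is no better than cubic. The difficulty is not an artifact: exponents of floating-point numbers can encode shortest-path problems (see \cite{GNY25}). This leaves the following question:
\begin{center}
\emph{Can the RNA partition function be approximated as fast as RNA can be folded?}
\end{center}

\subsection{Our results}

We show that it can. Our result applies to \emph{loop models} (Definition~\ref{def:model}). These include McCaskill's model and nearest-neighbor models \cite{TM10} at any fixed temperature, and they allow position-specific energies and forbidden pairs.

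\begin{theorem}[Main]\label{thm:main}
Given a loop model on $n$ bases with constant parameters, and $0<\eps<1$, a deterministic algorithm approximates $Z$ and all $p_{ij}$ within a factor $1\pm\eps$ in time
\[
n^{(3+\omega)/2+o(1)}\polylog(1/\eps).
\]
Afterwards, independent samples from the Boltzmann distribution, each within total variation distance $\eps$, can be drawn in $n^{1+o(1)}\polylog(1/\eps)$ time per sample.
\end{theorem}

Time is measured on a word RAM with $O(\log n)$-bit words. The exponent is below $2.686$ by \cite{ADV25}, and at most $2.625$ by the recent bound $\omega\le9/4$ \cite{Ope26}. The error is relative even for exponentially unlikely pairs. Like other algorithms built on fast matrix multiplication, ours is not intended to be practical.

Corollary~\ref{cor:power} extends the theorem to interior loops of unbounded size and to logarithmic multiloop penalties. The standard recursions for these features take $O(n^3)$ \cite{LZP99} and $O(n^4)$ \cite{WDWM17} operations, respectively. Corollary~\ref{cor:cfg} gives the same bound for the inside--outside algorithm \cite{Bak79} on a class of weighted grammars that includes all those in which every rule has positive probability.

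The exponent cannot be lowered without progress on a well-studied problem. An integer matrix has \emph{bounded differences} if horizontally or vertically adjacent entries differ by $O(1)$.

\begin{theorem}\label{thm:lower}
Suppose that all $p_{ij}$ can be approximated within a factor $2$ in time $O(n^{\alpha})$, $\alpha\ge2$, for loop models with $r=1$, $L=0$ and $w=O(\log n)$. Then the $(\min,+)$-product of two $n\times n$ bounded-difference matrices can be computed in time $O(n^\alpha\polylog n)$.
\end{theorem}

Our algorithm takes $n^{(3+\omega)/2+o(1)}$ time on these models too (Theorem~\ref{thm:general}). By \cite{BGSV19}, any $\alpha<(3+\omega)/2$ would also improve RNA folding and language edit distance.

We know of no earlier subcubic word-RAM bound for these partition functions. General $(\min,+)$-product was recently shown to be subcubic, with exponent $2.9995$ \cite{AV26} and then $2.9964$ \cite{SY26}. Counting versions of those algorithms plausibly give an exponent slightly below $3$ for our problem. We do not use them.

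\subsection{Technical overview}

\subsubsection{Exponents and mantissas}
The only cubic step in McCaskill's algorithm is a sum over split points, $\sum_kS(i,k)F(k,j)$. Valiant's decomposition groups its terms into matrix products. To approximate a product $AB$, write each entry as a mantissa times a power of two. The $(\max,+)$-product of the exponents gives the order of magnitude of each output entry. Only terms whose exponent is within $O(\log(n/\eps))$ of the maximum matter, and we need the sum of their mantissa products.

This reduction to weighted witness counting is due to Feng and Jin \cite{FJ25}, who used it for convolutions in \#Knapsack. We need a matrix version. We obtain it by carrying weights through the monotone $(\min,+)$-product algorithm of \cite{CDXZ22}, in the deterministic form of \cite{JPSX26}.

\subsubsection{Making the tables monotone}
The reduction of \cite{BGSV19} relies on bounded differences, which fail for loop energies: one additional base can close a long hairpin and change a table entry exponentially. Half of the property survives in the simplest models. Appending an unpaired base to a loop costs a bounded factor, so $F(k,j+1)\ge2^{-w}F(k,j)$, and the rows of $F$ are monotone after rescaling.

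With coaxial stacking even this fails, because some tables describe a helix that must be followed immediately by another helix. We therefore let every state of the model skip an unpaired base at a tiny weight $\zeta$. This changes the weight of each structure by a factor of at most $1+\eps$. It restores the inequality for all tables used in products, at a cost of only $\sqrt{\log(1/\zeta)}$ in the running time.

\subsubsection{Small blocks and outside values}
Without bounded differences, the exponents in an $s\times s$ block may still range over $\Theta(n)$. A block product then costs $s^{1+\omega/2}\sqrt n$. This is affordable, because there are only $O((n/s)^2)$ such products and $\omega\ge2$.

Base-pair probabilities require a second, outside pass, whose tables we do not assume to be monotone. Each of its products has an inside table as one factor. That factor may be monotone along the summation index instead of the output index, so our product algorithm handles both orientations.

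\subsection{Open problems}
Theorem~\ref{thm:lower} uses position-specific energies and all the probabilities $p_{ij}$. It leaves open whether $Z$ alone, for a fixed four-letter model, can be approximated in $n^{\omega+o(1)}$ time. Our method also does not cover constraints that force a base to pair with an unspecified partner, or arbitrary probabilistic grammars.

\subsection*{Paper Organization}
Section~\ref{sec:prelim} defines loop models. Section~\ref{sec:tools} states the matrix product theorem and uses it to evaluate a general class of recursions. Section~\ref{sec:main} proves Theorem~\ref{thm:main} and its extensions. Section~\ref{sec:product} proves the matrix product theorem, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation and assumptions}
Logarithms have base $2$. For $x,y\ge0$, write $x\approx_\delta y$ if $e^{-\delta}y\le x\le e^\delta y$. This relation preserves zeros and is preserved by sums and maxima. Errors add under products and under successive approximations.

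Real numbers are stored in floating point. Each input weight is assumed to be available to relative error $\delta$ in time $\polylog(n/\delta)$. All size parameters, and $\log(1/\eps)$, are at most polynomial in $n$. The notation $\hO(\cdot)$ hides factors $n^{o(1)}\polylog(1/\eps)$, or $M^{o(1)}\polylog(1/\delta)$ in statements with parameters $M$ and $\delta$. As usual, an $o(1)$ in an exponent means that each fixed positive value is attained by some algorithm.

We use the following standard consequence of fast matrix multiplication and Kronecker substitution (see \cite{AGM97}). The exponent $\omega$ is the same over $\mathbb Q$ and $\mathbb C$ \cite[Chapter 15]{BCS97}.

\begin{lemma}\label{lem:mm}
Two $s\times s$ matrices over $\Z[x]/(x^Q-1)$ with $\beta$-bit coefficients can be multiplied deterministically in time $s^{\omega+o(1)}Q\beta\polylog(sQ\beta)$.
\end{lemma}

\subsection{Loop models}
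Each pair $(i,j)$ of a structure closes a \emph{loop}. Its \emph{elements} are the maximal pairs nested inside $(i,j)$, called \emph{branches}, and the unpaired bases between $i$ and $j$ that lie inside no branch. The \emph{exterior loop} is defined in the same way for the whole sequence.

\begin{definition}\label{def:model}
In a \emph{loop model} with integer parameters $r,w\ge1$ and $L\ge0$, the weight of a structure is the product of the nonnegative weights of its loops:
\begin{itemize}
\item A \emph{hairpin}, a loop with no branch closed by $(i,j)$, has weight $h(i,j)$.
\item An \emph{interior loop}, with one branch $(k,l)$, has weight $g(i,j,k,l)$. This includes stacks and bulges. The weight is zero if the loop has more than $L$ unpaired bases.
\item A \emph{multiloop}, with at least two branches, has weight $\tr(C_{ij}T_1\cdots T_m)$. Here $T_1,\dots,T_m$ correspond to its elements from left to right. An unpaired base $x$ contributes $U_x$, and a branch $(k,l)$ contributes $B_{kl}$. All these are nonnegative $r\times r$ matrices.
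\item The exterior loop has a weight of the same form, with matrices $C',U'_x,B'_{kl}$.
\end{itemize}
We require $Z>0$ and two further conditions.
\begin{description}
\item[Boundedness.] Nonzero matrix entries lie in $[2^{-w},2^w]$. A nonzero weight of a hairpin or interior loop with $t$ unpaired bases lies in $[2^{-w(t+1)},2^{w(t+1)}]$.
\item[Stability.] If $t$ of the factors $U_x$ or $U'_x$ are omitted from the product for a loop, the resulting trace is at most $2^{wt}$ times the weight of that loop.
\end{description}
\end{definition}

\begin{remark}
McCaskill's model has $r=1$. Stability then holds whenever all $U_x$ and $U'_x$ are positive. The usual choice of $L$ is $30$. To forbid a pair, give weight zero to all loops it closes.

Dangling ends and coaxial stacks are optional interactions among $O(1)$ consecutive elements of a loop, possibly including the closing pair. Their energies are finite and depend on the bases involved, and the weight of the loop is summed over all sets of disjoint interactions. A weighted automaton that remembers the interaction in progress gives matrices with $r=O(1)$. Stability holds because reinserting one omitted base interrupts at most one interaction. Deleting that interaction is an $O(1)$-to-one map that changes weights by a bounded factor.
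\end{remark}

\section{Basic algorithmic primitives}\label{sec:tools}

\subsection{Products with a monotone factor}

\begin{theorem}\label{thm:product}
Let $s\le M$ and $0<\delta<1$. Let $A,B$ be floating-point matrices with at most $s$ rows and columns and with entries in $\{0\}\cup[2^{-M},2^M]$. Suppose that every row of $B$ is nondecreasing. Then each of $AB$ and $AB^{\mathsf T}$, when defined, can be approximated entrywise in the sense of $\approx_\delta$ in deterministic time $\hO(s^{1+\omega/2}M^{1/2})$.
\end{theorem}

We defer the proof to Section~\ref{sec:product}.

\subsection{Interval systems}

Consider tables $X_1,\dots,X_q$ indexed by the pairs $0\le i<j\le n$. An \emph{item} is a triple $e=(\mu,i,j)$, with \emph{length} $|e|=j-i$ and \emph{inside value} $X(e)=X_\mu(i,j)$. Write $(\mu',i',j')\prec(\mu,i,j)$ if $[i',j']\subsetneq[i,j]$, or if the intervals are equal and $\mu'<\mu$.

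\begin{definition}\label{def:system}
An \emph{interval system} with positive integer parameters $q,d,w$ has a root item $e^*$, and each of its tables is of one of two kinds.
\begin{itemize}
\item A \emph{product table} satisfies $X_\mu(i,j)=\sum_{i<k<j}Y(i,k)Y'(k,j)$ for two fixed tables $Y,Y'$ of the system, called its \emph{factors}.
\item In a \emph{linear table}, each item has an equation $X(e)=\gamma_0+\sum_{t\ge1}\gamma_tX(e_t)$ with at most $d$ items $e_t\prec e$. Either $\gamma_0=0$ or $|\log\gamma_0|\le w|e|$. For $t\ge1$ we have $\gamma_t>0$ and $|\log\gamma_t|\le w(1+|e|-|e_t|)$.
\end{itemize}
The system is \emph{regular} if every table $Y$ that occurs as a factor satisfies
\begin{equation}\label{eq:regular}
Y(i,j+1)\ge2^{-w}Y(i,j)\qquad(0\le i<j<n).
\end{equation}
\end{definition}

A \emph{derivation} of $e$ chooses one summand in the equation of $e$, and recursively a derivation of each item in that summand. Its weight is the product of the chosen $\gamma$'s. Thus $X(e)$ is the total weight of the derivations of $e$.

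Items strictly decrease along each path of a derivation, and different branches have intervals with disjoint interiors. So no item occurs twice. Let the \emph{outside value} $\Out(e)$ be the total weight of the partial derivations of $e^*$ in which exactly one node, the item $e$, is left unexpanded. Then $X(e)\Out(e)$ is the total weight of the derivations of $e^*$ that contain $e$.

Classifying by the parent of $e$ gives a recursion for $\Out(e)$. It is $\mathbf 1[e=e^*]$ plus the following contributions:
\begin{itemize}
\item A term $\gamma X(e)$ in the equation of a linear item $e'$ contributes $\gamma\Out(e')$.
\item For a product table $X_\mu$ with factors $Y,Y'$, each triple $i<k<j$ contributes $\Out(\mu,i,j)Y'(k,j)$ to the item $Y(i,k)$, and $\Out(\mu,i,j)Y(i,k)$ to the item $Y'(k,j)$.
\end{itemize}

Define $\rho(\mu,i,j)=2q(j-i-1)+\mu\le2qn$. For every summand in the equation of an item $e$, Definition~\ref{def:system} gives
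\begin{equation}\label{eq:rho}
1+\sum_{e'\text{ in the summand}}\rho(e')\le\rho(e).
\end{equation}
Hence a derivation, partial or complete, has at most $2qn$ nodes. The length differences at its linear nodes and the lengths of its leaves add up to at most $n$. Its weight, if nonzero, therefore lies in $[2^{-3wqn},2^{3wqn}]$. Each node has at most $n+d+2$ options, so all nonzero inside and outside values lie in
\begin{equation}\label{eq:range}
[2^{-M_0},2^{M_0}],\qquad M_0=O\bigl(qn(w+\log n)\bigr).
\end{equation}

\subsection{Evaluating a regular system}

The next lemma is Valiant's decomposition \cite{Val75}, stated so that it can also be run backwards. Let $N$ be the least power of two above $n$. A \emph{dyadic interval} of size $s=2^a$ is a set $\{ts,\dots,ts+s-1\}$, intersected with $\{0,\dots,n\}$.

\begin{lemma}\label{lem:schedule}
The pairs $0\le i<j\le n$ can be ordered, and the triples $i<k<j$ partitioned into \emph{blocks} $I\times K\times J$ of dyadic intervals of equal size, so that:
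\begin{enumerate}
\item $(i',j')$ precedes $(i,j)$ whenever $[i',j']\subsetneq[i,j]$;
\item for each block, all pairs in $I\times K$ and in $K\times J$ precede all pairs in $I\times J$;
\item there are at most $2(N/s)^2$ blocks of size $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Order the pairs by the integer obtained by interleaving the binary digits of $N-1-i$ and $j$. This integer increases with each of the two arguments, which gives (1).

For a triple $i<k<j$, take the largest power of two $s$ with $\lfloor i/s\rfloor<\lfloor k/s\rfloor<\lfloor j/s\rfloor$. Let $I,K,J$ be the dyadic intervals of size $s$ containing $i,k,j$. Every triple of $I\times K\times J$ yields the same block, so the blocks form a partition. By maximality of $s$, the interval $K$ shares its dyadic parent with $I$ or with $J$. This gives (3).

Finally, the pairs of $I\times J$ are consecutive in the order. A pair of $I\times K$ or $K\times J$ lies outside $I\times J$, and by (1) it precedes some pair of $I\times J$. So it precedes all of them.
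\end{proof}

\begin{theorem}\label{thm:system}
For a regular interval system, values $\tilde X(e)\approx_\eps X(e)$ and $\tOut(e)\approx_\eps\Out(e)$ for all items can be computed deterministically in time
\[
\hO\bigl(q^{3/2}w^{1/2}n^{(3+\omega)/2}+qdn^2\bigr).
\]
If $X(e^*)>0$, a derivation of $e^*$ can then be sampled in time $\hO(qdn)$, within total variation distance $\eps$ of the distribution proportional to weight.
\end{theorem}
\begin{proof}
Let $\delta=\eps/(c_0(n+d)q^2n^2)$ for a large constant $c_0$. We read coefficients, perform scalar operations and call Theorem~\ref{thm:product} with error $\delta/\poly(n)$. Only nonnegative numbers are added. So each computed sum is $\approx_\delta$ the exact sum of its terms, evaluated at the stored values.

\paragraph{Inside pass.}
Visit the pairs in the order of Lemma~\ref{lem:schedule}. Consider a block $I\times K\times J$ and a product table with factors $Y,Y'$. Just before the first pair of $I\times J$ is visited, approximate the matrix product $\tilde Y[I,K]\,\tilde Y'[K,J]$ and add it to accumulators for that table. Both matrices are final by Lemma~\ref{lem:schedule}(2).

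When $(i,j)$ is visited, finalize $\tilde X_1(i,j),\dots,\tilde X_q(i,j)$ in this order. A product table takes the value of its accumulator, and a linear table evaluates its equation. If $X_\mu$ is a factor and $j>i+1$, then raise the value to $2^{-w}\tilde X_\mu(i,j-1)$ if it is smaller.

The stored factors thus satisfy \eqref{eq:regular} exactly. Multiplying column $j$ by $2^{wj}$ makes their rows nondecreasing. This scaling is exact. In a product $AB$ it is undone on the columns of the output, and in a product $AB^{\mathsf T}$ it is compensated on the columns of $A$. So Theorem~\ref{thm:product} applies whenever $B$ is a submatrix of a stored factor.

We claim that $\tilde X(e)\approx_{\rho(e)\delta}X(e)$. Before the value is raised, this follows by induction from \eqref{eq:rho}. Raising it preserves the claim, because induction and \eqref{eq:regular} give
\[
2^{-w}\tilde X_\mu(i,j-1)\le\exp(\rho(e)\delta)\,2^{-w}X_\mu(i,j-1)\le\exp(\rho(e)\delta)\,X_\mu(i,j).
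\]

\paragraph{Outside pass.}
Start with the accumulator $1$ for $e^*$ and $0$ for all other items. Visit the pairs, and the tables within a pair, in reverse order. When an item is reached, its accumulator becomes its final value $\tOut$. A linear item then passes its contributions to the items in its equation.

Consider again a block and a product table $X_\mu$ with factors $Y,Y'$. Once all pairs of $I\times J$ have been visited, let $D$ be the $I\times J$ matrix of values $\tOut(\mu,i,j)$. Add approximations of
\[
D\,\tilde Y'[K,J]^{\mathsf T}\qquad\text{and}\qquad\bigl(D^{\mathsf T}\,\tilde Y[I,K]\bigr)^{\mathsf T}
\]
to the accumulators of $Y$ on $I\times K$ and of $Y'$ on $K\times J$, respectively. These pairs have not yet been visited, and both products are covered by Theorem~\ref{thm:product}.

Every contribution in the outside recursion is made exactly once. Passing from a parent to a child adds at most $(2qn+1)\delta$ to the error. A chain of items has at most $qn$ members, so the total error is at most $3q^2n^2\delta\le\eps$.

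\paragraph{Running time.}
By \eqref{eq:range}, all calls to Theorem~\ref{thm:product} can use $M=O(M_0)$. Since $\omega\ge2$, they take total time
\[
\sum_{s=2^a\le N}q\,(N/s)^2\cdot\hO\bigl(s^{1+\omega/2}M^{1/2}\bigr)=\hO\bigl(qn^{1+\omega/2}M^{1/2}\bigr).
\]
The linear tables take $\hO(qdn^2)$ time.

\paragraph{Sampling.}
We use stochastic traceback with the two-sided scan of \cite{Pon08}. At an item $e$, draw $\theta\in[0,1)$ with $\lceil\log(1/\delta)\rceil$ random bits. Scan the summands at their stored values, and choose the first at which the running sum exceeds $\theta\tilde X(e)$. Report failure if there is none.

Each running sum, divided by $\tilde X(e)$, is within $O(qn\delta)$ of its exact value. So one choice has total variation error $O((n+d)qn\delta)$, and the at most $2qn$ choices have total error at most $\eps$.

At a product item, scan in the order $k=i+1,j-1,i+2,j-2,\dots$. Choosing $k$ then takes $O(\min\{k-i,j-k\})$ steps. A position lies in the shorter part at most $\log n$ times, so these steps total $O(n\log n)$. The linear items take $O(qdn)$ steps.
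\end{proof}

\section{Main algorithm}\label{sec:main}

\subsection{Loop models (proof of Theorem~\ref{thm:main})}

We prove the theorem for general parameters.

\begin{theorem}\label{thm:general}
For a loop model with parameters $r,w,L$, the approximations in Theorem~\ref{thm:main} can be computed in time
$\poly(r)\cdot\hO\bigl(w^{1/2}n^{(3+\omega)/2}+L^2n^2\bigr)$.
Each sample takes time $\poly(r)\cdot\hO((L+1)^2n)$.
\end{theorem}
\begin{proof}
Let $\zeta$ be the largest power of two that is at most $2^{-w}\eps/(16n)$. Replace every $U_x$ by $\bar U_x=U_x+\zeta\,\mathrm{Id}$, and likewise every $U'_x$.

Expand the new product for a loop with $m$ unpaired bases. By stability, its trace is at least the old weight and at most
\[
\sum_{t=0}^m\binom mt\zeta^t2^{wt}=(1+\zeta2^w)^m
\]
times the old weight. So the weight of every structure is multiplied by a factor in $[1,e^{\eps/16}]$, and it suffices to solve the perturbed model with error $\eps/16$.

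The pair of indices $(i,j)$ now refers to the bases $i+1,\dots,j$. Let $P(i,j)$ be the total weight of the structures on these bases that contain the pair $(i+1,j)$, not counting the exterior loop.

We also use four $r\times r$ matrix-valued tables. Each sums, over structures on these bases regarded as part of a multiloop, the product of the matrices of the elements times the weights of the loops inside the branches. The table $F$ covers structures with exactly one branch, which starts at base $i+1$. The tables $G$, $H$ and $S$ cover those with exactly one, at least two, and at least one branch, respectively.

Set $P(i,i+1)=0$, and drop all terms that refer to an empty interval. Splitting before the last branch in the equation for $H$, we obtain McCaskill's recursions in matrix form:
\begin{align*}
P(i,j)&=h(i+1,j)+\sum_{i+1<k<l<j}g(i+1,j,k,l)\,P(k-1,l)+\tr\bigl(C_{i+1,j}H(i+1,j-1)\bigr),\\
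F(i,j)&=P(i,j)\,B_{i+1,j}+F(i,j-1)\,\bar U_j,\\
G(i,j)&=F(i,j)+\bar U_{i+1}\,G(i+1,j),\\
H(i,j)&=\sum_{i<k<j}S(i,k)\,F(k,j),\\
S(i,j)&=G(i,j)+H(i,j).
\end{align*}
Define $F',G',H',S'$ in the same way from $B'$ and $\bar U'$. Let $V'(i,i+1)=\bar U'_{i+1}$ and $V'(i,j)=V'(i,j-1)\bar U'_j$. The root is the item $\tr\bigl(C'(V'(0,n)+S'(0,n))\bigr)$, which is the perturbed partition function.

Make one scalar table for each matrix entry. Make one product table for each pair of entries $S_{ab},F_{bc}$ and each pair $S'_{ab},F'_{bc}$. List the product tables first, then $P$, then the others in the order of their definition. This is an interval system with $q=O(r^3)$ and $d=O(L^2+r^2)$. By boundedness, its third parameter can be taken to be $O(w+\log(n/\eps))$.

The system is regular. Structures in which base $j+1$ is unpaired contribute $S(i,j)\bar U_{j+1}$ to $S(i,j+1)$. Hence, entrywise,
\[
S(i,j+1)\ge S(i,j)\,\bar U_{j+1}\ge\zeta\,S(i,j),
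\]
and the same holds for $F$, $S'$ and $F'$.

A derivation of the root determines a structure, whose pairs are the $(i,j)$ for which it contains the item $P(i-1,j)$. The derivations of one structure differ only in the matrix indices they choose, and their weights sum to the weight of that structure. So the probability of $(i,j)$ is the inside value of $P(i-1,j)$ times its outside value, divided by the value of the root. Theorem~\ref{thm:system} now gives all the claims.
\end{proof}

\subsection{Power-law loop weights}

The entropy of a long loop with $m$ unpaired bases is modeled by a factor $m^{-\kappa}$, for a constant $\kappa>0$. We replace this factor by a short sum of exponentials, a device used for DNA melting in \cite{FF77}. The following lemma is standard (see \cite{BM10}).

\begin{lemma}\label{lem:exp}
For fixed $\kappa>0$ and $0<\delta<1/2$, there are $O(\log^2(n/\delta))$ explicit pairs of positive numbers $(\lambda_\nu,z_\nu)$, with $|\log\lambda_\nu|,|\log z_\nu|=O(\log(n/\delta))$, such that
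$\sum_\nu\lambda_\nu z_\nu^m\approx_\delta m^{-\kappa}$ for $1\le m\le n$.
\end{lemma}
\begin{proof}
Poisson summation for the function $y\mapsto\exp(\kappa y-me^y)$, with step $\tau>0$, gives
\[
\tau\sum_{\nu\in\Z}\exp(\kappa\nu\tau-me^{\nu\tau})=\sum_{t\in\Z}\Gamma(\kappa+2\pi\mathrm it/\tau)\,m^{-\kappa-2\pi\mathrm it/\tau}.
\]
Since $|\Gamma(\kappa+\mathrm iy)|=O(e^{-|y|})$, a suitable $\tau=\Theta(1/\log(1/\delta))$ makes the right side $(1\pm\delta/4)\Gamma(\kappa)m^{-\kappa}$.

Keep only the $\nu$ with $(\delta/n)^c\le e^{\nu\tau}\le c\log(n/\delta)$. For a large constant $c$, the omitted terms sum to at most $(\delta/4)\Gamma(\kappa)n^{-\kappa}$. Take $\lambda_\nu=\tau e^{\kappa\nu\tau}/\Gamma(\kappa)$ and $z_\nu=\exp(-e^{\nu\tau})$.
\end{proof}

\begin{corollary}\label{cor:power}
Theorem~\ref{thm:main} remains true after either or both of the following changes to the model, where $m_0,c,\kappa,\chi$ are positive constants.
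\begin{enumerate}
\item The weight of each multiloop with $m$ unpaired bases is multiplied by $\varphi(m)$. Here $\varphi$ is a fixed positive function, proportional to $m^{-\kappa}$ for $m>m_0$.
\item An interior loop with $x$ and $y$ unpaired bases on its two sides, where $x+y>L$, has weight
\[
\alpha_\theta(i,j)\,\beta_\theta(k,l)\,\chi^{|x-y|}\,(x+y)^{-\kappa}.
\]
The type $\theta$ depends only on $\min\{x,c\}$, $\min\{y,c\}$, and $x-y$ truncated to $[-c,c]$. The nonzero values of $\alpha_\theta$ and $\beta_\theta$ lie in $[2^{-w},2^w]$.
\end{enumerate}
\end{corollary}

The form in (2) accommodates the bulge, mismatch and asymmetry terms that nearest-neighbor models use for long loops.

\begin{proof}
We may take $m_0$ and $c$ to be integers. Apply Lemma~\ref{lem:exp} with $\delta=\eps/(32n)$. This changes the weight of each structure by a factor within $e^{\pm\eps/32}$.

For (1), use an automaton with counter states $0,\dots,m_0$ and one further state for each $\nu$. It starts in state $0$ and ignores branches. An unpaired base increments the counter, or moves from $m_0$ to state $\nu$ with weight $\lambda_\nu z_\nu^{m_0+1}$, or stays in state $\nu$ with weight $z_\nu$. With suitable final weights it computes the approximation $\tilde\varphi(m)$. Take Kronecker products of its matrices with the given ones. Stability is preserved because $\tilde\varphi(m-1)=O(\tilde\varphi(m))$. The parameters become $r=O(\log^2(n/\eps))$ and $w=O(\log(n/\eps))$.

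For (2), write $(x,y)$ as $(t+s,t)$ with $s\ge0$, or as $(t,t+s)$ with $s\ge1$. Let $a=\max\{c,L+1\}$. Split the range of each of $s$ and $t$ into the singletons below $a$ and the ray $[a,\infty)$. This gives $O(1)$ cells. On each cell, $\theta$ is constant and $x+y>L$ holds everywhere or nowhere.

Consider the cell with $(x,y)=(t+s,t)$ and $s,t\ge a$. For each $\nu$, add the linear tables
\[
E(i,j)=\beta_\theta(i+1,j)P(i,j)+z_\nu^2E(i+1,j-1),\qquad
E'(i,j)=E(i,j)+\chi z_\nu E'(i+1,j).
\]
Unrolling them shows that the contribution of this cell and this $\nu$ to $P(i,j)$ is
\[
\alpha_\theta(i+1,j)\,\lambda_\nu\,\chi^az_\nu^{3a}\,E'(i+1+2a,\,j-1-a).
\]
For the other cells, exchange the two sides if necessary, drop the recursive term that belongs to a singleton range, and use the corner of the cell as the offset. We have added $O(\log^2(n/\eps))$ tables, none of which is a factor. The proof of Theorem~\ref{thm:general} therefore applies unchanged.
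\end{proof}

\subsection{Weighted context-free grammars}

Consider a grammar in Chomsky normal form whose rules have weights in $[2^{-w},2^w]$. A \emph{preterminal} is a nonterminal with no binary rule. Call the grammar \emph{extensible} if, for every other nonterminal $A$ and every terminal $\sigma$, it has rules $A\to AT$ and $T\to\sigma$ for some $T$. Grammars in which every possible rule has positive probability are extensible, with or without a separate set of preterminals.

\begin{corollary}\label{cor:cfg}
For an extensible grammar $\mathcal G$ and a string of length $n\ge2$, all inside and outside weights of the nonterminals other than preterminals can be approximated within a factor $1\pm\eps$ in deterministic time $\poly(|\mathcal G|)\cdot\hO(w^{1/2}n^{(3+\omega)/2})$.
\end{corollary}
\begin{proof}
Make a linear table $X_A$ of inside weights for each such nonterminal $A$, and a product table for each ordered pair of them. A preterminal spans exactly one symbol. So a rule with one preterminal child gives a linear term, and a rule with two gives a constant. Extensibility gives $X_A(i,j+1)\ge2^{-2w}X_A(i,j)$. Apply Theorem~\ref{thm:system}.
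\end{proof}

\section{Products with a monotone factor}\label{sec:product}

\subsection{Weighted witness sums}

Call a triple $(a,b,c)$ of $s\times s$ integer matrices \emph{structured} if one of the following holds:
\begin{itemize}
\item[(I)] $b_{kj}$ and $c_{ij}$ are monotone in $j$, for each fixed $k$ and $i$;
\item[(II)] $a_{ik}$ and $b_{kj}$ are monotone in $k$, for each fixed $i$ and $j$.
\end{itemize}

\begin{lemma}\label{lem:witness}
Let $(a,b,c)$ be structured, with entries in $[-M,M]$, where $M\ge s$. Let $u,v$ be matrices of $\beta$-bit nonnegative integers. Then all the sums
\[
\sigma_{ij}=\sum_{k:\ a_{ik}+b_{kj}=c_{ij}}u_{ik}v_{kj}
\]
can be computed deterministically in time $s^{1+\omega/2}M^{1/2+o(1)}\poly(\beta)$.
\end{lemma}

The hierarchy of segments below comes from \cite{CDXZ22}, and the choice of the modulus from \cite{JPSX26}. Those algorithms treat a run of triples with equal entries as one unit, which is not possible when the triples carry different weights. We refine the segments down to single triples, and $M\ge s$ makes this affordable. We give the whole argument.

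\begin{proof}
We may assume that $M$ exceeds a large constant. Index from $0$, and put $\Delta(i,k,j)=a_{ik}+b_{kj}-c_{ij}$. Let $t$ denote the index $j$ in case (I) and $k$ in case (II). Fixing the other two indices gives a \emph{line}, and there are $s^2$ lines.

On a line, $\Delta$ is a constant plus $f(t)+g(t)$, where $f$ and $g$ are monotone. These functions are $b_{kt}$ and $-c_{it}$ in case (I), and $a_{it}$ and $b_{tj}$ in case (II).

For $0\le\ell\le H:=\lceil\log M\rceil$, call the triple at position $t$ an \emph{$\ell$-cut} if
\[
2^\ell\mid t,\quad\text{or}\quad\lfloor f(t)/2^\ell\rfloor\ne\lfloor f(t-1)/2^\ell\rfloor,\quad\text{or}\quad\lfloor g(t)/2^\ell\rfloor\ne\lfloor g(t-1)/2^\ell\rfloor.
\]
The $\ell$-cuts divide each line into \emph{$\ell$-segments}, each beginning with a cut. Monotonicity and $s\le M$ give three properties:
\begin{itemize}
\item[(a)] A line has $O(M/2^\ell)$ $\ell$-segments, and the $0$-segments are single triples.
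\item[(b)] An $(\ell+1)$-segment is a union of at most four $\ell$-segments. These, and the $H$-segments of a line, can be found by binary search.
\item[(c)] On an $\ell$-segment, $\Delta$ varies by less than $2^{\ell+1}$.
\end{itemize}

Form the multiset
\[
\mathcal Y=\{\Delta(\tau)+y:\ 0\le\ell\le H,\ \tau\text{ an $\ell$-cut},\ y\in\Z,\ |y|<2^{\ell+1}\}.
\]
By (a) it has $O(s^2M\log M)$ elements, each of absolute value at most $7M$. Let $\Phi(Q)$ be the number of its \emph{nonzero} elements that are divisible by $Q$.

\begin{claim}\label{claim:modulus}
Given an integer $1\le Q_0\le M$, one can find in time $Q_0s^\omega M^{o(1)}$ an integer $Q\le Q_0M^{o(1)}$ with $\Phi(Q)\le s^2M^{1+o(1)}/Q_0$.
\end{claim}
\begin{proof}
Let $R=2^{\lceil\sqrt{\log M}\rceil}$ and start with $Q=1$. While $Q<Q_0$, multiply $Q$ by the prime $p\in(R,2R]$, not dividing $Q$, that minimizes $\Phi(Qp)$. There are at most $\sqrt{\log M}+1$ rounds, and at the end $Q_0\le Q<2RQ_0$.

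By Chebyshev's bound, at least $R/\log M$ primes are available in each round. A nonzero element of $\mathcal Y$ has at most $2\log M$ prime divisors. By averaging, the chosen prime satisfies
\[
\Phi(Qp)\le\Phi(Q)\,\frac{2\log^2M}{R}\le\Phi(Q)\,\frac{4\log^2M}{p}.
\]
The final modulus thus has $\Phi(Q)\le|\mathcal Y|\,(4\log^2M)^{\sqrt{\log M}+1}/Q$, as required.

It remains to compare the values $\Phi(m)$ for the candidates $m=Qp$. We may count the zeros of $\mathcal Y$ as well, since their number does not depend on $m$. So it suffices to know, for each $\ell$, how many $\ell$-cuts have each residue of $\Delta$ modulo $m$.

Each of the three conditions defining a cut depends on just one of the index pairs $(i,k)$, $(k,j)$, $(i,j)$. Hence the indicator of \emph{not} being an $\ell$-cut has the form $\xi_{ik}\xi'_{kj}\xi''_{ij}$, for explicit $0/1$ matrices $\xi,\xi',\xi''$. The residue counts of the non-cuts are the coefficients of
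\[
\sum_{i,j}\xi''_{ij}\,x^{-c_{ij}}\sum_k\bigl(\xi_{ik}x^{a_{ik}}\bigr)\bigl(\xi'_{kj}x^{b_{kj}}\bigr)\ \in\ \Z[x]/(x^m-1).
\]
We compute this polynomial by Lemma~\ref{lem:mm}, and subtract it from the same expression with all-ones matrices. Only $M^{o(1)}$ such products are needed.
\end{proof}

Apply the claim with $Q_0=\lceil(Ms^{2-\omega})^{1/2}\rceil$. Note that $1\le Ms^{2-\omega}\le M$. Multiply the matrices $(u_{ik}x^{a_{ik}})$ and $(v_{kj}x^{b_{kj}})$ over $\Z[x]/(x^Q-1)$. In entry $(i,j)$, the coefficient of $x^{c_{ij}\bmod Q}$ equals $\sigma_{ij}$ plus the contributions of the \emph{false} triples, those for which $\Delta$ is a nonzero multiple of $Q$. We list the false triples and subtract their contributions one at a time.

Call an $\ell$-segment with first triple $\tau$ \emph{live} if $\Delta(\tau)+y$ is a nonzero multiple of $Q$ for some $|y|<2^{\ell+1}$. This can be tested in constant time. Over all levels there are at most $\Phi(Q)$ live segments, and by (c) every segment containing a false triple is live.

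Start from the $O(s^2)$ segments of level $H$. Discard those that are not live, split the others by (b), and repeat down to level $0$. There we test each remaining triple directly. This finds every false triple once and examines $O(s^2+\Phi(Q))$ segments. The total time is
\[
\bigl(Q_0s^\omega+s^2M/Q_0\bigr)M^{o(1)}\poly(\beta)=s^{1+\omega/2}M^{1/2+o(1)}\poly(\beta).\qedhere
\]
\end{proof}

\subsection{The approximate product (proof of Theorem~\ref{thm:product})}

We adapt the reduction of \cite[Section 6.2]{FJ25}. Pad both matrices to $s\times s$: pad $A$ with zeros, and pad $B$ by repeating its last column and adding zero rows. Let $D=B$ in case (I) and $D=B^{\mathsf T}$ in case (II). Then $D_{kj}$ is nondecreasing in $j$ or in $k$, respectively, and we must approximate $AD$. Put $W=\lceil\log(64s/\delta)\rceil$.

\paragraph{Removing zeros.}
Replace every zero of $A$ and $D$ by $2^{-3M-W}$. This preserves monotonicity and increases each entry of the product by at most $(\delta/64)2^{-2M}$. Nonzero entries of the original product are at least $2^{-2M}$. So it suffices to approximate the new product with error $\delta/2$, and to output zero for estimates below $2^{-2M-1}$.

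\paragraph{Exponents.}
Let $b_{kj}=\lfloor\log D_{kj}\rfloor$, and define
\[
a_{ik}=\begin{cases}\lfloor\log A_{ik}\rfloor&\text{in case (I)},\\ \max_{k'\ge k}\lfloor\log A_{ik'}\rfloor&\text{in case (II)},\end{cases}
\qquad c_{ij}=\max_k\,(a_{ik}+b_{kj}).
\]
The triple $(a,b,c)$ is structured. In case (I), each row of $c$ is a maximum of nondecreasing sequences. In case (II), $a_{ik}$ is nonincreasing in $k$. Moreover,
\begin{equation}\label{eq:env}
A_{ik}<2^{a_{ik}+1},\qquad D_{kj}<2^{b_{kj}+1},\qquad (AD)_{ij}\ge2^{c_{ij}}.
\end{equation}
Only the last inequality in case (II) needs an argument. Let $k$ attain $c_{ij}$, and let $k'\ge k$ attain $a_{ik}$. Then $A_{ik'}D_{k'j}\ge2^{a_{ik}}D_{kj}\ge2^{c_{ij}}$.

We compute $c$ by the usual scaling method. Temporarily shift $a$ and $b$ into $[0,O(M+W)]$, and let $c^{(\ell)}$ be the $(\max,+)$-product of $\lfloor a/2^\ell\rfloor$ and $\lfloor b/2^\ell\rfloor$. It is zero for some $\ell=O(\log(M+W))$. The entries of $c^{(\ell)}-2c^{(\ell+1)}$ lie in $\{0,1,2\}$, and each triple
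\[
\bigl(\lfloor a/2^\ell\rfloor,\ \lfloor b/2^\ell\rfloor,\ 2c^{(\ell+1)}+t\bigr),\qquad t\in\{0,1,2\},
\]
is structured. Three calls to Lemma~\ref{lem:witness} with unit weights therefore determine $c^{(\ell)}$: in each entry, take the largest $t$ with a nonzero count.

\paragraph{Mantissas.}
Let $u_{ik}=\lfloor2^{W-a_{ik}}A_{ik}\rfloor$ and $v_{kj}=\lfloor2^{W-b_{kj}}D_{kj}\rfloor$. By \eqref{eq:env}, these integers have at most $W+1$ bits. For $0\le t<W$, let $\sigma^{(t)}$ be the output of Lemma~\ref{lem:witness} on $(a,b,c-t)$ with the weights $u,v$. Our estimate is
\[
\tilde C_{ij}=\sum_{t=0}^{W-1}2^{c_{ij}-t-2W}\sigma^{(t)}_{ij}.
\]

Consider one term $A_{ik}D_{kj}$. If $a_{ik}+b_{kj}\le c_{ij}-W$, the term is omitted, and it is smaller than $2^{c_{ij}+2-W}$. Otherwise it is included once, with two mantissas in $[0,2)$ each rounded down by less than $2^{-W}$. The loss is again at most $2^{c_{ij}+2-W}$. Summing over $k$ and using \eqref{eq:env},
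\[
0\le(AD)_{ij}-\tilde C_{ij}\le4s\,2^{-W}(AD)_{ij}\le\frac\delta{16}(AD)_{ij}.
\]
We made $O(W+\log M)$ calls to Lemma~\ref{lem:witness}, each with entries of size $O(M+W)$ and with $\beta=O(W)$. This proves the theorem.\qed

\section{Reduction from bounded-difference product (proof of Theorem~\ref{thm:lower})}\label{sec:lower}

After negating the entries, our task is to compute $c_{ij}=\max_k(a_{ik}+b_{kj})$ for $m\times m$ integer matrices whose adjacent entries differ by at most a constant integer $K\ge1$. Subtracting constants, assume $a_{11}=b_{11}=0$. All entries then have absolute value at most $2Km$.

Let $\lambda=\lceil8\log m\rceil+5$ and $n=8m+1$. For $1\le i,k,j\le m$, define three kinds of pairs:
\begin{itemize}
\item \emph{left pairs} $(2i,\,3m+2k)$, with hairpin weight $2^{\lambda a_{ik}}$;
\item \emph{right pairs} $(3m+2k+1,\,6m+2j)$, with hairpin weight $2^{\lambda b_{kj}}$;
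\item \emph{outer pairs} $o_{ij}=(2i-1,\,6m+2j+1)$.
\end{itemize}
Take $r=1$. Set $B=1$ on left and right pairs, and $C=B'=1$ on outer pairs. Set $U_x=2^{-K\lambda}$ and $U'_x=C'=1$. All other weights are zero. Each left or right pair encloses at least $m$ bases, so this is a loop model with $L=0$ and $w=2K\lambda=O(\log n)$.

Any two pairs of the same kind overlap as intervals, so they cannot be branches of the same loop. Hence a nonempty structure of positive weight consists of one outer pair $o_{ij}$, one left pair with indices $(i',k)$, and one right pair with indices $(k',j')$, where $i'\ge i$, $k'\ge k$ and $j'\le j$. Its multiloop has $2t$ unpaired bases, where $t=(i'-i)+(k'-k)+(j-j')$. By bounded differences, its weight is
\[
2^{\lambda(a_{i'k}+b_{k'j'}-2Kt)}\le2^{\lambda(a_{ik}+b_{kj})},
\]
with equality when $t=0$.

At most $m^4$ such structures contain $o_{ij}$. So the probability of $o_{ij}$ lies between $2^{\lambda c_{ij}}/Z$ and $m^42^{\lambda c_{ij}}/Z$. If $\tilde p(o_{ij})$ approximates it within a factor $2$, then
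\[
\left|\log\frac{\tilde p(o_{ij})}{\tilde p(o_{11})}-\lambda(c_{ij}-c_{11})\right|\le4\log m+2<\frac\lambda2.
\]
Rounding recovers every $c_{ij}-c_{11}$, and $c_{11}$ can be computed directly in $O(m)$ time.\qed

\end{document}
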